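\documentclass[12pt,oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Q{\mathbb{Q}}
\newcommand\PP{\mathbb{P}}
\newcommand\E{\mathbb{E}}
\newcommand\OO{\mathcal{O}}
\newcommand\I{\mathcal{I}}
\newcommand\one{\mathbf{1}}
\newcommand\eps{\epsilon}
\newcommand\tg{\tilde g}
\newcommand\tc{\tilde c}
\DeclareMathOperator{\PGL}{PGL}
\numberwithin{equation}{section}

\title[Hyperbolas and projective copies]{Sharp exponents for hyperbolas on grids and for projective copies of a pattern}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Three points determine a M\"obius transformation. We prove that, for counting copies of a large pattern, two are enough: if $X$ has at least $\eps^{-C}$ points, then $m$ complex numbers contain $\OO_\eps(m^{2+\eps})$ M\"obius images of $X$. In $\PP^d$ the exponent is $d+1$. Both exponents are optimal. The proof combines entropy with the product formula. Polynomial partitioning then gives the Szemer\'edi--Trotter bound for hyperbolas that are rich in the columns of a grid, a setting in which that bound fails for parabolas.
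\end{abstract}
\maketitle

\section{Introduction}

By the theorem of Szemer\'edi and Trotter \cite{ST}, a set $P$ of points and a set $L$ of lines in $\R^2$ have $\OO(|P|^{2/3}|L|^{2/3}+|P|+|L|)$ incidences. Pach and Sharir \cite{PS} extended this to curves, with exponents governed by the number of degrees of freedom. For algebraic curves, Wang, Yang and Zhang \cite{WYZ} showed that this number may be replaced by the dimension of the family. Write $\I(P,L)$ for the set of pairs $(p,l)\in P\times L$ with $p\in l$.

\begin{thm}[Wang--Yang--Zhang]\label{WYZthm}
Let $P\subset\R^2$ be finite, and let $L$ be a finite set of curves, no two with a common component, from a fixed algebraic family of dimension $s$. Then
\[
|\I(P,L)|=\OO\bigl(|P|^{\frac{s}{2s-1}}|L|^{\frac{2s-2}{2s-1}}+|P|+|L|\bigr),
\]
with a constant depending on the family.
\end{thm}

\subsection*{Notation}
Both $A\lesssim B$ and $A=\OO(B)$ mean $|A|\le CB$. From now on the constant is absolute unless subscripts list its parameters. We write $H$ for Shannon entropy, and $\E[Z;\mathcal A]$ for $\E[Z\one_{\mathcal A}]$.

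\medskip

Theorem \ref{WYZthm} comes from the initial bound $\OO(|P|^s+|L|)$. It has been improved by cutting curves into pseudo-segments, by Sharir and Zahl \cite{SZ} in general and further by Chan and Zheng \cite{CZ} for circles and parabolas. These results keep the exponent $s$ of the initial bound, as they must, since they apply to parabolas. For any fixed $N$ and large $m$, there are $\gtrsim_N m^3$ quadratic polynomials that map $\{1,\dots,N\}$ into $\{1,\dots,m\}$.

For other families the dimension should still be an overcount. The basic example is the three-dimensional family of graphs of M\"obius transformations, studied by Elekes and Kir\'aly \cite{EK} and by Solymosi and Tardos \cite{SoT}. The theory of Elekes and Szab\'o \cite{ES} saves a power in problems of this kind (see also \cite{BB,BZ}). For instance, Raz, Sharir and de Zeeuw \cite{RSZ} obtain the exponent $8/3$ in place of $3$ for hypersurfaces in $\C^4$ with no group structure. Our main result finds the true exponent for the M\"obius family. It is the exponent for lines.

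\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $0<\eps\le1/2$, and let $X,Y\subset\PP^1(\C)$ be finite sets with $|X|\ge\eps^{-C}$. Then
\[
|\{g\in\PGL_2(\C):gX\subset Y\}|\lesssim_\eps|Y|^{2+\eps}.
\]
\end{thm}

Nothing is assumed about $X$ except its size. The exponent $2$ cannot be lowered for any $X$, because Elekes and Erd\H os \cite{EE} constructed $m$ complex numbers with $m^{2-o(1)}$ similar copies of any given pattern. The theorem fails over finite fields, where one can take $Y$ to be the whole projective line.

By a \emph{hyperbola} we mean the graph in $\R^2$ of a real M\"obius transformation. This includes the lines that are not parallel to an axis.

\begin{thm}\label{incidence}
For every $\eps>0$ there is $\eta>0$ with the following property. Let $P\subset\R^2$ be a nonempty finite set covered by $t$ vertical lines, and let $L$ be a finite set of hyperbolas. Then
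\begin{equation}\label{incbound}
|\I(P,L)|\lesssim_\eps|P|^{\frac23+\eps}|L|^{\frac23}+|P|+|L|+|P|^{-\eta}\,t\,|L|.
\end{equation}
\end{thm}

Trivially $|\I(P,L)|\le t|L|$. So \eqref{incbound} gives the Szemer\'edi--Trotter bound, up to $|P|^\eps$ and with no restriction on $|L|$, when the average curve has a point of $P$ on at least a proportion $C_\eps|P|^{-\eta}$ of the columns. The standard grid examples are of this type. The lines $y=ax+b$ with positive integers $a\le M$, $b\le Mt$, on the grid $\{1,\dots,t\}\times\{1,\dots,2Mt\}$, show that the first term is sharp up to $\eps$. The parabolas $y=ax^2+bx+c$ with $a\le t$, $b\le t^2$, $c\le t^3$ have $t^7$ incidences with $\{1,\dots,t\}\times\{1,\dots,3t^3\}$, while $|P|^{2/3}|L|^{2/3}\lesssim t^{20/3}$. Hence \eqref{incbound} is false for parabolas.

Theorem \ref{main} extends to every dimension. A set in $\PP^d$ is in \emph{general position} if no $d+1$ of its points lie on a hyperplane.

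\begin{thm}\label{projective}
There is an absolute constant $C$ with the following property. Let $d\ge1$ and $0<\eps\le1/2$. Let $X,Y\subset\PP^d(\C)$ be finite sets, with $X$ in general position and $|X|\ge(d/\eps)^C$. Then
\[
|\{g\in\PGL_{d+1}(\C):gX\subset Y\}|\lesssim_{d,\eps}|Y|^{d+1+\eps}.
\]
\end{thm}

The trivial exponent is $d+2$. The affine copies of an integer pattern in $\{1,\dots,M\}^d$ show that $d+1$ is optimal.

All three theorems follow from an initial bound which says that, inside any finite set of M\"obius transformations, two values almost determine the transformation.

\begin{lem}[Initial bound]\label{initial}
There is an absolute constant $C$ with the following property. Let $0<\eps\le1/2$, and let $X\subset\PP^1(\C)$ have $N\ge\eps^{-C}$ points. If $g$ is a random variable with values in a finite set $Q\subset\PGL_2(\C)$, then
\[
\binom N2^{-1}\sum_{\{a,b\}\subset X}H(g\mid ga,gb)\le\eps\log|Q|+\OO_N(1).
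\]
\end{lem}

The proof runs as follows. A counterexample yields a random walk on $Q$, with a spectral gap, in which each step changes $g$ but keeps two of its values. We move the walk to a number field and follow the preimage $g^{-1}y$ of a test point. The product formula forces this preimage to be distributed like a point of $X$, at a typical place, even after two values of $g$ are revealed. Then $\log\|g^{-1}y\|$, suitably normalized, is almost a martingale with large increments. This is incompatible with stationarity.

We take several ideas from OpenAI's work on pinned and unit distances \cite{O1,O2} and from Solymosi's treatment \cite{So}: specializing to a number field, measuring logarithmic distances by counting cells, and passing to an extremal subconfiguration to gain expansion. The energy argument in Lemma \ref{equi} is of the kind used for the equidistribution of small points \cite{BR,FRL}.

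We do not prove the conjectured Szemer\'edi--Trotter bound for circles and arbitrary point sets (see \cite[Chapter 7]{BMP}). A circle is a M\"obius graph in the coordinates $(z,\bar z)$, but there each point has its own column. Our argument needs the columns used by a curve to be independent of the curve, and we cannot remove the last term of \eqref{incbound}. We also do not know whether Theorem \ref{main} holds for patterns of one fixed size.

\section{Proof of Theorems \ref{main} and \ref{incidence}}

\subsection{The initial bound}\label{initialsection}
Let $X\subset\PP^1(\C)$ be finite, let $\Gamma$ be a nonempty set of two-element subsets of $X$, and let $\mu$ be a finitely supported probability measure on $\PGL_2(\C)$. Choose $e\in\Gamma$ uniformly, and choose $g,g'$ with law $\mu$, all independently. Put
\[
F=(e,\,g|_e),
\]
where $g|_e$ is the restriction of the map $g$ to the two points of $e$. Let $\tg$ be a conditionally independent copy of $g$ given $F$. Thus $\tg$ agrees with $g$ on $e$, and $(e,\tg)$ has the same law as $(e,g)$.

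The next proposition is proved in Section \ref{heightsection}.

\begin{prop}\label{nowalk}
There is an absolute constant $C_0$ such that, for $0<\gamma\le1/2$ and $\beta=\gamma^{C_0}$, the following conditions cannot all hold:
\begin{enumerate}
\item[(a)] $|X|\le\beta|\Gamma|$;
\item[(b)] $\Pr(g=\tg\mid e)\le\beta$ for every $e\in\Gamma$;
\item[(c)] $\E|\phi(g)-\phi(\tg)|^2\ge\gamma\,\E|\phi(g)-\phi(g')|^2$ for every real function $\phi$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Lemma \ref{initial}]
Put $\gamma=\eps/2$ and $\beta=\gamma^{C_0}$. Take $C$ so large that $N-1\ge2/(\beta\gamma^2)$. For a nonempty graph $\Gamma$ on $X$, define
\begin{equation}\label{functional}
\Phi(\Gamma)=\max_\mu\Bigl(\frac1{|\Gamma|}\sum_{e\in\Gamma}H(g\mid g|_e)-\gamma H(g)\Bigr),
\end{equation}
where $\mu$ runs over all laws of $g$ on $Q$. Then $0\le\Phi(\Gamma)\le\log|Q|$. Let $\Gamma_0$ be the complete graph. It suffices to reach a contradiction when $\Phi(\Gamma_0)$ exceeds both $\gamma\log|Q|$ and a large constant depending on $N$.

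Choose $\Gamma$ to maximize $|\Gamma|^{1/2}\Phi(\Gamma)$, and let $\mu$ attain the maximum in \eqref{functional}. Comparison with $\Gamma_0$ gives $\Phi(\Gamma)\ge\Phi(\Gamma_0)$ and $|\Gamma|\ge\gamma^2|\Gamma_0|$. The second inequality implies (a).

For (c), we may assume $\E\phi(g)=0$. The expression in \eqref{functional} equals $(1-\gamma)H(g)$ minus the average of $H(g|_e)$. Along the measures $(1+\tau\phi)\mu$, its second derivative at $\tau=0$ is
\[
-(1-\gamma)\E\phi(g)^2+\E\bigl(\E[\phi(g)\mid F]^2\bigr).
\]
This is at most $0$ by maximality. Therefore
\[
\E|\phi(g)-\phi(\tg)|^2=2\E\phi(g)^2-2\E\bigl(\E[\phi(g)\mid F]^2\bigr)\ge2\gamma\E\phi(g)^2,
\]
which is (c).

For (b), let $\theta(g)$ be the set of $e\in\Gamma$ for which
\[
\mu(g)\le\tfrac\beta2\,\mu\{q\in Q:q|_e=g|_e\},
\]
and put $\alpha=|\theta(g)|/|\Gamma|$. Condition on a value $\theta$ of $\theta(g)$. If $e\notin\theta$, then fewer than $2/\beta$ elements with this value share any given restriction to $e$. Hence, for the conditioned measure, the expression in \eqref{functional} is at most
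\[
\alpha\,\Phi(\theta)+\log(2/\beta)\le\sqrt\alpha\,\Phi(\Gamma)+\log(2/\beta).
\]
Here we used the choice of $\Gamma$; the first term is absent if $\theta$ is empty. On average, conditioning on $\theta(g)$ lowers each $H(g\mid g|_e)$ by at most $H(\theta(g))\le N^2$, and it does not raise $H(g)$. Thus
\[
\tfrac12\E(1-\alpha)\le\E(1-\sqrt\alpha)\le\frac{N^2+\log(2/\beta)}{\Phi(\Gamma)}.
\]
Since $\Phi(\Gamma)$ is large, each fixed $e$ satisfies $\Pr(e\notin\theta(g))\le|\Gamma|\,\E(1-\alpha)\le\beta/2$. Given $e$ and $g$ with $e\in\theta(g)$, the probability that $\tg=g$ is at most $\beta/2$. So (b) holds too, contradicting Proposition \ref{nowalk}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Pass to a subset of $X$ of the least size allowed in Lemma \ref{initial} for the parameter $\eps/4$. Let $g$ be uniform on the finite set $Q=\{g:gX\subset Y\}$. For a suitable pair $\{a,b\}\subset X$,
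\[
\log|Q|=H(ga,gb)+H(g\mid ga,gb)\le2\log|Y|+\tfrac\eps4\log|Q|+\OO_\eps(1).
\]
The theorem follows since $2/(1-\eps/4)\le2+\eps$.
\end{proof}

\subsection{Polynomial method}
We use the partitioning theorem of Guth and Katz \cite[Theorem 4.1]{GK} in the plane.

\begin{prop}\label{partition}
Given a finite set $P\subset\R^2$ and an integer $D\ge1$, there is a nonzero polynomial of degree at most $D$ such that each component of the complement of its zero set contains $\OO(|P|/D^2)$ points of $P$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{incidence}]
Assume $\eps\le1/2$, and put $m=|P|$, $n=|L|\ge1$ and $N=\lceil\eps^{-C}\rceil$, with $C$ as in Theorem \ref{main}. Suppose that $P'$ is covered by $t'$ vertical lines. A hyperbola through $j\ge N$ points of $P'$ maps at least $\binom jN\ge j/N$ different $N$-sets of abscissae of $P'$ into the set of ordinates of $P'$. Theorem \ref{main} therefore gives, for every finite set $L'$ of hyperbolas,
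\begin{equation}\label{cellbound}
|\I(P',L')|\lesssim_\eps(t')^N|P'|^{2+\eps}+|L'|.
\end{equation}

Let $1\le D\le t$. Take the zero set from Proposition \ref{partition}, and add at most $D$ vertical lines, avoiding $P$, so that each strip contains at most $2t/D$ of the $t$ columns. Call the union $Z$. Let $P_i$ be the part of $P$ in the $i$th component of $\R^2\setminus Z$, and let $L_i$ consist of the curves of $L$ that enter this component.

A hyperbola not contained in $Z$ meets $Z$ in $\OO(D)$ points, so $\sum|L_i|\lesssim Dn$. At most $D$ hyperbolas are contained in $Z$, and any two have at most two common points. Hence $P\cap Z$ contributes $\OO(m+Dn)$ incidences. Also $\sum|P_i|^{2+\eps}\lesssim m^{2+\eps}D^{-2}$. Summing \eqref{cellbound} over the components, we obtain
\begin{equation}\label{partbound}
|\I(P,L)|\lesssim_\eps(t/D)^Nm^{2+\eps}D^{-2}+Dn+m.
\end{equation}
This holds for $D>t$ as well, because $|\I(P,L)|\le tn$. Now put $\eta=\eps/N$ and
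\[
D=\bigl\lceil\max(m^{2/3}n^{-1/3},\,tm^{-\eta})\bigr\rceil.
\]
Then \eqref{partbound} gives \eqref{incbound} with $2\eps$ in place of $\eps$.
\end{proof}

\section{An estimate for projective copies}

We reduce to the projective line by projecting from $d-1$ points of the pattern.

\begin{proof}[Proof of Theorem \ref{projective}]
Put $\eps'=\eps/(4d^2)$. Pass to a subset of $X$ with $N+d-1$ points, where $N$ is the least size allowed in Lemma \ref{initial} for $\eps'$. The set $Q=\{g:gX\subset Y\}$ is finite, and we let $g$ be uniform on it.

Let $Z\subset X$ have $d-1$ points. Then $g$ induces a projective isomorphism
\[
g_Z:\PP(\C^{d+1}/\operatorname{span}Z)\longrightarrow\PP(\C^{d+1}/\operatorname{span}gZ).
\]
Conditioned on $g|_Z$, this is a random map between two fixed projective lines, with at most $|Q|$ values. By general position, the $N$ points of $X\setminus Z$ have distinct images in the first line. Lemma \ref{initial} shows that
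\begin{equation}\label{quotient}
H(g_Z\mid g|_Z,ga,gb)\le\eps'\log|Q|+\OO_N(1)
\end{equation}
on average over distinct $a,b\in X\setminus Z$.

Let $x_0,\dots,x_d$ be distinct points of $X$, and put $Z_j=\{x_i:i\ne0,j\}$ for $1\le j\le d$. Once the points $gx_0,\dots,gx_d$ are known, $g$ is given in suitable bases by a diagonal matrix with entries $\kappa_0,\dots,\kappa_d$. The map $g_{Z_j}$ determines $\kappa_j/\kappa_0$. Hence
\[
\log|Q|\le(d+1)\log|Y|+\sum_{j=1}^dH(g_{Z_j}\mid gx_0,\dots,gx_d).
\]
Averaging over $x_0,\dots,x_d$ and using \eqref{quotient}, we get
\[
(1-d\eps')\log|Q|\le(d+1)\log|Y|+\OO_{d,\eps}(1).
\]
Finally, $(d+1)/(1-d\eps')\le d+1+\eps$.
\end{proof}

\section{Random walks over number fields}\label{heightsection}

In this section we prove Proposition \ref{nowalk}. Suppose that (a), (b) and (c) hold. The constant $C_0$ is chosen last, and no implicit constant depends on it.

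Choose vectors representing the points of $X$, and matrices representing the support of $\mu$. Write $a\wedge b$ for the determinant of two vectors. Consider the $\Q$-algebra generated by all the entries, together with the inverses of those numbers $\det g$, $a\wedge b$ and $ga\wedge g'a$ that are nonzero. Its quotient by a maximal ideal is a number field $K$. Passing to this quotient keeps distinct points and transformations distinct, and it preserves exactly the relations $ga=g'a$. We may therefore assume that everything is defined over $K$.

Let $\nu$ be the law of a random endpoint of $e$. For $b$ in its support, let $\nu_b$ be the uniform measure on the neighbours of $b$ in $\Gamma$. If $b$ has law $\nu$ and $a,a'$ are independent samples from $\nu_b$, we call $(a,a')$ a \emph{sibling pair}. Both $a$ and $a'$ then have law $\nu$, and the edges $\{a,b\}$ and $\{a',b\}$ are each uniform on $\Gamma$. By (a),
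\begin{equation}\label{atoms}
\max_x\nu(x)\le\beta,\qquad\Pr(a=a')\le\frac{|X|}{2|\Gamma|}\le\beta.
\end{equation}

\subsection{Balls and heights}
For a place $v$ of $K$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value to an algebraic closure $\overline K_v$. Put $n_v=[K_v:\Q_v]/[K:\Q]$. The weights of the infinite places add up to $1$, and the product formula says that $\sum n_v\log|s|_v=0$ for $s\in K^\times$.

We give $\overline K_v^{\,2}$ the norm $\|z\|_v=\|A_vz\|$. The norm on the right is the maximum norm at finite places and the Euclidean norm at infinite places. The matrices $A_v\in\mathrm{SL}_2(\overline K_v)$ are chosen in Lemma \ref{balls}, and almost all of them are the identity. Using operator norms, put
\[
\delta_v(a,b)=\frac{|a\wedge b|_v}{\|a\|_v\|b\|_v},\qquad\lambda_v=-\log\delta_v\ge0,\qquad d_v(g)=\log\bigl(\|g\|_v\|g^{-1}\|_v\bigr).
\]
We often omit the subscript $v$. Since $\|g^{-1}\|=\|g\|/|\det g|$,
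\begin{equation}\label{lipschitz}
\delta(ga,gb)\le\exp(d(g))\,\delta(a,b).
\end{equation}

The number $d_v(g^{-1}g')$ is the distance between the images of a base point under $g$ and $g'$, in a tree if $v$ is finite and in hyperbolic $3$-space if $v$ is infinite. In both spaces the distance is of negative type, that is, it equals $\|\phi(\cdot)-\phi(\cdot)\|^2$ for a map $\phi$ into a Hilbert space (see \cite{FH} and \cite[Chapter 2]{BHV}). Applying (c) to each coordinate of $\phi$ gives
\begin{equation}\label{poincare}
\gamma\,\E d_v(g^{-1}g')\le\E d_v(g^{-1}\tg).
\end{equation}

At each place we define a measure $dw$ on a family of \emph{balls} $w\subset\PP^1(\overline K_v)$.

If $v$ is finite, then $\delta$ is an ultrametric. We use the closed balls of radius $r\in(0,1)$, with counting measure at each radius, integrated against $dr/r$. Every ball is called \emph{small}, and we put $w^+=w$.

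If $v$ is infinite, we identify $\PP^1$ with the unit sphere in such a way that $\delta=\sin(\varphi/2)$ for points at angle $\varphi$. The balls are the caps of angular radius $\rho\in(0,\pi/2)$, with the measure $dA\,d\rho/(\pi\sin^3\rho)$, where $dA$ is area measure on the centres. This is the Crofton measure on hyperbolic planes. A cap $w$ is \emph{small} if $\rho\le10^{-3}$, and then $w^+$ is the concentric cap of radius $100\rho$. The caps through a given point have measure $\OO(d\rho/\rho)$ at radius $\rho$. The caps that are not small have total measure $\OO(1)$. The image of $dw$ under $w\mapsto w^+$ is at most a constant times $dw$.

\begin{lem}\label{balls}
The following hold at every place.
\begin{enumerate}
\item[(i)] The balls containing two distinct points $a,b$ have measure $\lambda(a,b)$.
\item[(ii)] If $\{a,a'\}$ and $\{c,c'\}$ are disjoint, then the small balls $w$ with $a,c\in w$ and $a',c'\notin w^+$ have measure
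\[
\lesssim|\lambda(a,c)+\lambda(a',c')-\lambda(a,c')-\lambda(a',c)|.
\]
\item[(iii)] We can choose $A_v$ so that $\nu(w^+)\le2/3$ for every small ball $w$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) This is clear at a finite place. At an infinite place, let $W(\varphi)$ be the measure for two points at angle $\varphi$. The centres within distance $\rho>\varphi/2$ of both points form a lens. Its area has derivative $-2\sin\psi$ with respect to $\varphi$, where $2\psi$ is the distance between the corners of the lens, so that $\cos\rho=\cos\psi\cos(\varphi/2)$. Substituting $u=\cot\rho$ and $k=\cot(\varphi/2)$, we find
\[
W'(\varphi)=-\frac2\pi\int_{\varphi/2}^{\pi/2}\frac{\sin\psi}{\sin^3\rho}\,d\rho=-\frac2{\pi k}\int_0^k\sqrt{k^2-u^2}\,du=-\frac k2.
\]
Since $W(\pi)=0$, this gives $W(\varphi)=-\log\sin(\varphi/2)$.

(ii) Suppose that such a ball exists. Put $r=\delta(a,c)$ and $R=\min(\delta(a,a'),\delta(a,c'))$. At a finite place the measure is $\log(R/r)$, and the ultrametric inequality gives
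\[
\frac{\delta(a,c')\,\delta(a',c)}{\delta(a,c)\,\delta(a',c')}\ge\frac Rr.
\]
At an infinite place, the radius of every such cap satisfies $r\le\rho\le R/49$. So the measure is $\lesssim\log(R/(49r))$, and by the triangle inequality the displayed ratio is at least $R/(4r)$.

(iii) Take an affine coordinate in which $\infty\notin X$, and a closed disc of least radius with $\nu$-measure at least $1/3$. The radius is positive by \eqref{atoms}. Let $A_v$ pass to this coordinate and then map the disc affinely to the unit disc. If $w^+$ misses the unit disc, then $\nu(w^+)\le2/3$. Otherwise $w^+$ lies in a disc of radius less than $1$, so $\nu(w^+)<1/3$. For almost all $v$ the points of $X$ have distinct reductions, and we take the identity instead.
\end{proof}

For $x\in X$, define the height $h(x)=\sum n_v\log\|x\|_v$. By the product formula,
\begin{equation}\label{pairheight}
\sum_vn_v\lambda_v(a,b)=h(a)+h(b)\qquad(a,b\in X,\ a\ne b).
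\end{equation}
All our estimates are relative to the average height $T=\sum_x\nu(x)h(x)$. For a function $R$ on balls, we abbreviate
\[
\int R=\sum_vn_v\int R(w)\,dw.
\]
In particular we view $\nu$ as a function on balls, and put $S_\eta=\int_{\nu>\eta}\nu^2$.

\begin{lem}\label{heights}
There is an absolute constant $\eta_0>0$ such that the small balls with $\nu>\eta_0$ have total measure $\gtrsim1$. We have $T\gtrsim1$ and $\sum\nu(x)|h(x)|\lesssim T$. For $2\beta\le\eta<1$,
\begin{equation}\label{heavy}
S_\eta\lesssim T,\qquad\int_{\nu>\eta}\nu\lesssim\frac T\eta,\qquad\int_{\nu>\eta}1\lesssim\frac T{\eta^2},
\end{equation}
and, if $b$ has law $\nu$,
\begin{equation}\label{sibling}
S_\eta+\int_{\nu>\eta}\E(\nu_b-\nu)^2\le2T+\OO(\beta\eta^{-2}T).
\end{equation}
\end{lem}

\begin{proof}
At an infinite place, the caps with $10^{-3}/2\le\rho\le10^{-3}$ have a fixed finite measure, and the average of $\nu(w)$ over them is a positive absolute constant. This proves the first statement.

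By \eqref{pairheight}, $h(a)+h(b)\ge0$ for $a\ne b$. So at most one point $x_0$ has negative height, and in that case $T\ge(1-2\beta)|h(x_0)|$. It follows that $T\ge0$, that $h\ge-2T$, and that $\sum\nu(x)|h(x)|\lesssim T$. Let $a,a'$ be any random points with law $\nu$ and $\Pr(a=a')\le\beta$. Lemma \ref{balls}(i) gives
\begin{equation}\label{anypair}
\int\Pr(a,a'\in w,\ a\ne a')=\E[h(a)+h(a');a\ne a']\le2T+4\beta T.
\end{equation}
For independent $a,a'$, the integrand is at least $\nu^2-\beta\nu$. This proves \eqref{heavy}, and the case $\eta=\eta_0$ gives $T\gtrsim1$. For a sibling pair, the integrand is at least $\E\nu_b^2-\beta$. Since $\E\nu_b=\nu$, this proves \eqref{sibling}.
\end{proof}

\subsection{Test points}
Multiplying all the transformations on the left by a fixed element does not affect (a), (b) or (c). Multiply by the inverse of a suitable element of the support of $\mu$. By \eqref{poincare}, we may then assume that
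\begin{equation}\label{spread}
\Delta:=\sum_vn_v\E d_v(g)\le\gamma^{-1}\sum_vn_v\E d_v(g^{-1}\tg).
\end{equation}

At each place we take a test point $y\in\PP^1(\overline K_v)$. At a finite place we require $\delta(y,gx)=1$ for all $x\in X$ and all $g$ in the support of $\mu$. This is possible because the residue field is infinite. At an infinite place, $y$ is uniformly distributed on the sphere, and we discard the finitely many values $gx$.

The symbols $\E$ and $\Pr$ always refer to a fixed $v$ and $y$. For a quantity $R$ depending on $v$ and $y$, let $\langle R\rangle$ be its average over $y$, summed over $v$ with the weights $n_v$. From now on $\int$ also includes the average over $y$, while an integral written with $dw$ is taken at a fixed $v$ and $y$.

Put $c=g^{-1}y$ and $\tc=\tg^{-1}y$. These points are not in $X$. For $e=\{a,b\}$ and a ball $w$, define
\[
\chi(w)=\tfrac12|e\cap w|,\qquad\sigma(w)=\Pr(c\in w),\qquad\sigma_F(w)=\Pr(c\in w\mid F),
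\]
\[
f(e,g)=\tfrac12\bigl(\lambda(a,c)+\lambda(b,c)\bigr)=\int\chi(w)\one_{c\in w}\,dw.
\]
Since $e$ and $g$ are independent,
\begin{equation}\label{independence}
\E[\chi\one_{c\in w}]=\E[\chi\one_{\tc\in w}]=\E[\chi\sigma_F]=\nu\sigma.
\end{equation}
This is the identity that fails for arbitrary point sets.

\begin{lem}\label{identities}
Let $e=\{a,b\}$, and suppose that $g\ne\tg$ agree on $e$. Then
\begin{equation}\label{product}
\int\bigl(\chi\one_{c\in w}+\chi\one_{\tc\in w}-\one_{c,\tc\in w}\bigr)=h(a)+h(b),
\end{equation}
and at each place
\begin{equation}\label{step}
d(g^{-1}\tg)\le2f(e,g)+2f(e,\tg)+2\cdot\one_{v\mid\infty}.
\end{equation}
\end{lem}

\begin{proof}
The map $\tau=g^{-1}\tg$ fixes $a$ and $b$ and sends $\tc$ to $c$. It is represented by a matrix with
\[
\tau z=z+s\,(z\wedge b)\,a,\qquad\tau^{-1}z=z-\frac s\kappa\,(z\wedge b)\,a,
\]
where $s$ and $\kappa=1+s(a\wedge b)$ lie in $K^\times$. We have
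\[
z\wedge\tau z=s(z\wedge a)(z\wedge b),\qquad\tau z\wedge a=z\wedge a,\qquad\tau z\wedge b=\kappa\,(z\wedge b).
\]
Taking $z$ to represent $\tc$, we obtain
\[
|s|\,\|a\|\,\|b\|=\frac{\delta(c,\tc)}{\delta(a,c)\,\delta(b,\tc)},\qquad\Bigl|\frac s\kappa\Bigr|\,\|a\|\,\|b\|=\frac{\delta(c,\tc)}{\delta(b,c)\,\delta(a,\tc)}.
\]
Average the logarithms of these two equations and sum over the places. The product formula and Lemma \ref{balls}(i) give \eqref{product}. The same equations show that
\[
\log\|\tau\|\le\lambda(a,c)+\lambda(b,\tc)+\one_{v\mid\infty},\qquad\log\|\tau^{-1}\|\le\lambda(b,c)+\lambda(a,\tc)+\one_{v\mid\infty}.
\]
Adding these gives \eqref{step}.
\end{proof}

The spectral gap now shows that balls of small $\nu$-measure contribute little to $f$.

\begin{lem}\label{light}
We have $\Delta+\int\nu\sigma\lesssim\gamma^{-3}T$. For $0<\eta<1$,
\[
\int_{\nu\le\eta}\nu\sigma\lesssim\eta^{1/2}\gamma^{-3}T.
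\]
\end{lem}

\begin{proof}
Fix $v$ and $g$, and write $d=d_v(g)$. If $v$ is finite, then by \eqref{lipschitz} a ball containing $c$ and a point of $X$ has radius at least $\exp(-d)$. Hence $\int_{\nu\le\eta}\nu(w)\one_{c\in w}\,dw\le\eta d$.

Let $v$ be infinite. By \eqref{lipschitz}, the proportion of $y$ for which $c$ lies in a given cap of radius $\rho$ is $\lesssim\rho^2\exp(2d)$. We may count the relevant caps of radius $\rho$ either as caps through $c$ or as caps through a point with law $\nu$. So the average over $y$ of the same integral is
\[
\lesssim\int_0^{\pi/2}\min\bigl(\eta,\rho^2\exp(2d)\bigr)\frac{d\rho}\rho\lesssim\eta\bigl(1+d+\log(1/\eta)\bigr).
\]
Averaging over $g$ and summing over $v$ gives
\begin{equation}\label{lightraw}
\int_{\nu\le\eta}\nu\sigma\lesssim\eta^{1/2}(\Delta+1).
\end{equation}
By \eqref{spread}, \eqref{step}, \eqref{lightraw} and \eqref{heavy}, for $\eta\ge2\beta$ we have
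\[
\gamma\Delta\le4\int\nu\sigma+2\lesssim\eta^{1/2}\Delta+T/\eta.
\]
Take $\eta$ to be a small constant times $\gamma^2$. This gives the first assertion, and then \eqref{lightraw} gives the second.
\end{proof}

\subsection{Equidistribution}
With $b$ of law $\nu$, put
\[
V(w)=\E\bigl(\sigma_F(w)-\nu(w)\bigr)^2+\E\bigl(\nu_b(w)-\nu(w)\bigr)^2.
\]

\begin{lem}\label{equi}
For $\beta^{2/5}\le\eta<1$,
\[
|S_\eta-2T|+\int_{\nu>\eta}V\lesssim\eta^{1/2}\gamma^{-3}T.
\]
\end{lem}

\begin{proof}
Take the expectation of \eqref{product} over the event $g\ne\tg$. By (b) and Lemma \ref{heights}, the right side gives $2T+\OO(\beta T)$.

On the left side we use \eqref{independence}. A ball with $\nu\le\eta$ contributes at most $2\nu\sigma$. For a ball with $\nu>\eta$ we restore the event $g=\tg$, on which the integrand is at least $-1$. As $c$ and $\tc$ are independent given $F$, such a ball contributes at most
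\[
2\nu\sigma-\E\sigma_F^2+\beta=\nu^2-\E(\sigma_F-\nu)^2+\beta.
\]
By Lemma \ref{light} and \eqref{heavy},
\[
2T+\int_{\nu>\eta}\E(\sigma_F-\nu)^2\le S_\eta+\OO\bigl((\eta^{1/2}\gamma^{-3}+\beta\eta^{-2})T\bigr).
\]
Combine this with \eqref{sibling}, and note that $\beta\eta^{-2}\le\eta^{1/2}$.
\end{proof}

\subsection{An approximate martingale}
Fix $v$ and $y$. Put
\[
B(g)=\log\frac{\|g^{-1}y\|\,|\det g|^{1/2}}{\|y\|}.
\]
This does not depend on the matrix representing $g$, and $|B(g)|\le d(g)/2$. For $e=\{a,b\}$, the identities $g^{-1}y\wedge a=(y\wedge ga)/\det g$ and $ga\wedge gb=(a\wedge b)\det g$ give
\begin{equation}\label{conserved}
B(g)-f(e,g)=\frac12\log\frac{\delta(y,ga)\,\delta(y,gb)\,\delta(a,b)}{\delta(ga,gb)}.
\end{equation}
The right side depends only on $F$. Define
\[
u(g)=B(g)-\E[f\mid g],\qquad\zeta(e,g)=f-\E[f\mid g]-\E[f\mid e]+\E f.
\]
Then $\E[\zeta\mid g]=0$, and $u-\zeta$ depends only on $F$ by \eqref{conserved}. Moreover,
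\begin{equation}\label{drift}
\E[\zeta\mid F]=\int(\chi-\nu)(\sigma_F-\sigma)\,dw.
\end{equation}
Put $r=\E\bigl|\E[\zeta\mid F]\bigr|$. If $r$ vanished, each of $u$ and $u-\zeta$ would be a conditional expectation of the other, forcing $\zeta=0$. We need a quantitative form of this observation.

\begin{lem}\label{martingale}
For every $s\ge0$, we have $\E\bigl[|\zeta|;|u|\le s\bigr]\le4r+2\sqrt{rs}$.
\end{lem}

\begin{proof}
The case $s=0$ follows by taking a limit, so let $s>0$. Put $\Psi(x)=x^2/(4s)$ for $|x|\le2s$, and $\Psi(x)=|x|-s$ otherwise. This function is convex and $1$-Lipschitz. Jensen's inequality, conditional on $F$, gives
\[
\E\Psi(u)\ge\E\Psi\bigl(u-\zeta+\E[\zeta\mid F]\bigr)\ge\E\Psi(u-\zeta)-r.
\]
Since $\E[\zeta\mid g]=0$, it follows that
\[
\E\bigl[\Psi(u-\zeta)-\Psi(u)+\Psi'(u)\zeta\bigr]\le r.
\]
The expression in brackets is nonnegative. When $|u|\le s$, it equals $\zeta^2/(4s)$ if $|\zeta|\le s$, and by convexity it is at least $|\zeta|/4$ if $|\zeta|>s$. Apply the Cauchy--Schwarz inequality in the first case.
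\end{proof}

\begin{proof}[Proof of Proposition \ref{nowalk}]
By Lemma \ref{equi}, there is an absolute constant $C_1$ such that $\eta_1=\gamma^{C_1}$ satisfies $\eta_1\le\eta_0$ and $S_{\eta_1}\ge T$, provided $C_0$ is large enough. Put $\eta=\beta^{2/5}\le\eta_1$. At each $v$ and $y$, let
\[
s=\frac{8\,\E|u|}{\eta_1},\qquad G=\{g:|u(g)|\le s\},\qquad Z=\E\bigl[|\zeta|;g\in G\bigr].
\]
Markov's inequality gives $\Pr(g\notin G)\le\eta_1/8$. We estimate $\langle Z\rangle$ in two ways.

\emph{Upper bound.} Split \eqref{drift} according to whether $\nu\le\eta^{1/4}$. For the balls with $\nu\le\eta^{1/4}$, use \eqref{independence} to get
\[
\E|(\chi-\nu)(\sigma_F-\sigma)|\le\E(\chi+\nu)(\sigma_F+\sigma)=4\nu\sigma.
\]
For the other balls, use $\E(\chi-\nu)^2\le\nu$ and $\E(\sigma_F-\sigma)^2\le V$. By Lemma \ref{light}, \eqref{heavy} and Lemma \ref{equi},
\[
\langle r\rangle\le4\int_{\nu\le\eta^{1/4}}\nu\sigma+\Bigl(\int_{\nu>\eta^{1/4}}\nu\Bigr)^{1/2}\Bigl(\int_{\nu>\eta}V\Bigr)^{1/2}\lesssim\eta^{1/8}\gamma^{-3}T.
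\]
Lemma \ref{light} also gives $\langle s\rangle\lesssim\eta_1^{-1}(\Delta+\int\nu\sigma)\lesssim\eta_1^{-1}\gamma^{-3}T$. By Lemma \ref{martingale} and the Cauchy--Schwarz inequality,
\begin{equation}\label{upper}
\langle Z\rangle\lesssim\eta^{1/16}\eta_1^{-1/2}\gamma^{-3}T.
\end{equation}

\emph{Lower bound.} The small balls with $\nu>\eta_1$ have total measure at least $S_{\eta_1}-\OO(1)\ge T-\OO(1)$. By Lemma \ref{heights} their measure is also $\gtrsim1$, so it is $\gtrsim T$. Call such a ball \emph{regular} if $V(w)$ and $V(w^+)$ are both at most $\eta_1^2/1000$. Since $\nu(w^+)\ge\nu(w)>\eta$, Lemma \ref{equi} shows that those which are not regular have measure $\lesssim\eta_1^{-2}\eta^{1/2}\gamma^{-3}T$. For large $C_0$, the regular balls therefore have total measure $\gtrsim T$.

Take a sibling pair $(a,a')$ with common neighbour $b$, and put $e=\{a,b\}$ and $e'=\{a',b\}$. Independently of these points, take independent $g,g'$ with law $\mu$. Put $c=g^{-1}y$ and $c'=(g')^{-1}y$.

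Let $w$ be regular. Recall that $\nu(w)>\eta_1$ and $\nu(w^+)\le2/3$. Since $(\sigma-\nu)^2\le V$, we have $\sigma(w)\ge\eta_1/2$ and $\sigma(w^+)\le3/4$. By Chebyshev's inequality, the same two bounds hold for $\nu_b$ with probability at least $1/2$. Hence
\begin{equation}\label{event}
\Pr\bigl(a,c\in w,\ \ a',c'\notin w^+,\ \ g,g'\in G\bigr)\gtrsim\eta_1^2.
\end{equation}
On the other hand,
\begin{multline*}
\lambda(a,c)+\lambda(a',c')-\lambda(a,c')-\lambda(a',c)\\
=2\bigl(\zeta(e,g)+\zeta(e',g')-\zeta(e,g')-\zeta(e',g)\bigr).
\end{multline*}
Each of the four pairs on the right has the law of $(e,g)$. So the absolute value of this expression has expectation at most $8Z$ on the event $g,g'\in G$. Integrate \eqref{event} over the regular balls and apply Lemma \ref{balls}(ii). This gives
\begin{equation}\label{lower}
\langle Z\rangle\gtrsim\eta_1^2T.
\end{equation}

Since $T>0$, the bounds \eqref{upper} and \eqref{lower} imply that
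\[
\gamma^{C_0/40}=\eta^{1/16}\gtrsim\eta_1^{5/2}\gamma^3=\gamma^{3+5C_1/2}.
\]
As $\gamma\le1/2$, this is false when $C_0$ is a sufficiently large absolute constant.
\end{proof}

\end{document}
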